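\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newcommand{\sub}{\subseteq}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cU}{\mathcal U}
\newcommand{\cS}{\mathcal S}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title{Decoupling for degenerate hypersurfaces in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove uniform $\ell^p(L^p)$ decoupling for graphs and sublevel sets of polynomials in every dimension, as conjectured by Li and Yang. Decoupling for all smooth hypersurfaces follows. These results come from a decoupling theorem for arbitrary semialgebraic sets of any codimension, which also holds for sets definable in an o-minimal structure. For smooth convex functions of any number of variables, we prove $\ell^2(L^p)$ decoupling into the canonical caps.
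\end{abstract}

\maketitle

\section{Introduction}
Decoupling inequalities originate in the work of Wolff \cite{Wolff}. Bourgain and Demeter \cite{BD15,BD17} proved the sharp ones for hypersurfaces of non-zero Gaussian curvature. Where the curvature vanishes, the pieces have to be adapted to the surface, and Bourgain, Demeter and Kemp \cite{BDK} proposed decoupling into flat pieces. This was carried out for smooth planar curves by Yang \cite{Yang} and for smooth surfaces in $\R^3$ by Li and Yang \cite{LY21}. Guth, Maldague and Oh \cite{GMO} obtained an $\ell^2$ version in $\R^3$ and conjectured an $\ell^p$ version in all dimensions. Special classes in higher dimensions are treated in \cite{GLZZ,Kemp,LY24,LYradial}.

The closest earlier work is that of Li and Yang \cite{LY}. They settle the case of hypersurfaces in $\R^4$ and reduce the general case to polynomials with $\det D^2\phi\equiv0$. Their treatment of such polynomials uses a classification \cite{dBvdE} in three variables. In this paper we solve the problem in all dimensions, without any classification.

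\subsection{Formulation of decoupling}
We use the formulation of \cite{LY}. The geometric terms are defined in Section \ref{sec:notation}. Throughout,
\[
\alpha=\tfrac12-\tfrac1p .
\]

\begin{defn}
For a finite family $\cS$ of subsets of $\R^m$, let $D_{p,q}(\cS)$ be the least constant $D$ such that
\[
\Big\|\sum_{S\in\cS}f_S\Big\|_p\le D\Big(\sum_{S\in\cS}\|f_S\|_p^q\Big)^{1/q}
\]
for all Schwartz functions $f_S$ with Fourier support in $S$. We say that $\cS$ is $\ell^p(L^p)$ decoupled at cost $K$ if $D_{p,p}(\cS)\le K(\#\cS)^\alpha$.
\end{defn}

The only deep analytic input is the following theorem, from \cite[Theorem 1.1]{BD15} and \cite[Theorem 1.1]{BD17}.

\begin{thm}[Bourgain--Demeter]\label{thm:BD}
Let $Q(\xi)=\sum_{i=1}^r\pm\xi_i^2$, $2\le p\le\frac{2(r+2)}r$ and $0<s\le1$. Let $\cS$ consist of the sets
\[
\{(\xi,t):|\xi-x|\le s^{1/2},\ |t-Q(\xi)|\le s\},
\]
where $x$ runs over an $s^{1/2}$-separated subset of $[-1,1]^r$. Then $D_{p,p}(\cS)\lesssim_{\eps,p} s^{-\eps-r\alpha/2}$ for every $\eps>0$. If all the signs agree, then $D_{p,2}(\cS)\lesssim_{\eps,p} s^{-\eps}$.
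\end{thm}

\subsection{Decoupling for polynomials}
Let $\mathcal P_{n,d}$ be the set of real polynomials in $n$ variables, of degree at most $d$, that are bounded by $1$ on $[-1,1]^n$.

\begin{defn}
The following statements concern all $d\ge1$, $\phi\in\mathcal P_{n,d}$, $\eps\in(0,1]$ and $\delta\ll_{n,d}1$. In each, $\mathcal R$ is a boundedly overlapping family of parallelograms in $[-2,2]^n$ of width at least $\delta$. The constants and the overlap function may depend only on $n,d,\eps,p$.
\begin{enumerate}
\item[$U(n)$:] There is such a family $\mathcal R$ covering $[-1,1]^n$ whose members are $(\phi,\delta)$-flat, and $\{N^\phi_\delta(R):R\in\mathcal R\}$ is $\ell^p(L^p)$ decoupled at cost $O(\delta^{-\eps})$ for $2\le p\le\frac{2(n+2)}n$.
\item[$Z(n)$:] The conclusion of $U(n)$ holds when $\det D^2\phi\equiv0$.
\item[$S(n)$:] There is such a family $\mathcal R$ covering $\{x\in[-1,1]^n:|\phi(x)|\le\delta\}$, with $|\phi|\lesssim\delta$ on each member, and $\mathcal R$ is $\ell^p(L^p)$ decoupled at cost $O(\delta^{-\eps})$ for $2\le p\le\frac{2(n+1)}{n-1}$.
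\end{enumerate}
\end{defn}

Conjecture 1.7 of \cite{LY} asserts these three statements for every $n$. That paper reaches $Z(3)$, $U(3)$ and $S(4)$, and leaves $Z(4)$ and $U(4)$ open.

\subsection{Main results}
\begin{thm}\label{thm:main}
The statements $U(n)$, $Z(n)$ and $S(n)$ hold for all $n\ge1$. For $n\ge2$, the range in $Z(n)$ can be enlarged to $2\le p\le\frac{2(n+1)}{n-1}$.
\end{thm}

The range in $U(n)$ is the sharp range for the paraboloid. The enlarged range in $Z(n)$ extends the range $2\le p\le 4$ found in \cite{LY} for $n=3$.

\begin{cor}\label{cor:smooth}
For every $n$, the conclusion of $U(n)$ holds for every smooth function $\phi$ on $[-2,2]^n$. The constants, and the smallness required of $\delta$, may now depend on $\phi$ and $\eps$.
\end{cor}

We deduce these results from a theorem that assumes no smoothness and allows any codimension. Fix an o-minimal expansion of the real field \cite{vdD}. For the results above, the reader may take ``definable'' to mean ``semialgebraic''.

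\begin{thm}\label{thm:definable}
Let $1\le n\le m-1$, and let $\{E_s\}$ be a definable family of subsets of $[-1,1]^m$. If $n<m-1$, assume that $\dim E_s\le n$. For all $\eps,\delta\in(0,1)$, each $E=E_s$ has a cover $\cT$ by parallelograms with the following properties.
\begin{enumerate}
\item Each $T\in\cT$ has width at least $\delta$ and lies in $N_{2m\delta}(E)$.
\item $\sum_{T\in\cT}1_{\mu T}\le A\mu^A$ for all $\mu\ge1$.
\item $\cT$ splits into at most $A$ classes $\cT_\tau$. Within a class, volumes agree up to a factor $A\delta^{-\eps}$. For $2\le p\le\frac{2(n+2)}n$ and $\Lambda\ge1$,
\[
D_{p,p}(\{\Lambda T:T\in\cT_\tau\})\le A'\delta^{-\eps}(\#\cT_\tau)^\alpha .
\]
\end{enumerate}
Here $A$ depends only on the family and on $\eps$, and $A'$ depends also on $p,\Lambda$.
\end{thm}

By the triangle inequality, the estimate in (3) also holds for all of $\cT$.

\subsection{Decoupling for convex functions}
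For convex functions we obtain an $\ell^2$ inequality for an explicit cover, which does not depend on $\eps$. Let $\phi$ be convex and differentiable on a convex body $\Omega\sub\R^n$. Put
\[
\beta(x,y)=\phi(y)-\phi(x)-\nabla\phi(x)\cdot(y-x),\qquad S(x,\delta)=\{y\in\Omega:\beta(x,y)\le\delta\}.
\]
The convex sets $S(x,\delta)$ are the usual \emph{caps}; see \cite{BNW}. Call $X\sub\Omega$ \emph{$(\phi,\delta)$-separated} if $\beta(x,x')+\beta(x',x)>\delta$ for all distinct $x,x'\in X$. If $X$ is maximal, its caps cover $\Omega$.

\begin{thm}\label{thm:convex}
Let $\phi$ be convex on $\Omega$, and assume one of the following.
\begin{enumerate}
\item[(i)] $\phi$ is a polynomial of degree at most $d$, and $\beta\le1$ on $\Omega\times\Omega$.
\item[(ii)] $\Omega=[-1,1]^n$, and $\phi$ is smooth near $\Omega$.
\end{enumerate}
Then for $\eps,\delta\in(0,1)$, $2\le p\le\frac{2(n+2)}n$ and every $(\phi,\delta)$-separated set $X$,
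\[
D_{p,2}\big(\{N_\delta^\phi(S(x,\delta)):x\in X\}\big)\lesssim\delta^{-\eps}.
\]
The constant depends only on $n,d,\eps,p$ in case (i), and on $\phi,\eps,p$ in case (ii).
\end{thm}

Flat covers with $\ell^2$ decoupling were known for smooth convex functions when $n\le2$ \cite{Yang,LY21}. For $n=1$, Roy \cite{Roy} has removed the smoothness assumption. In the non-convex case we do not prove that our cover has nearly the least cardinality among flat covers; the conjecture does not ask for this.

\subsection{Outline of the paper}
The proof of Theorem \ref{thm:definable} repeatedly rescales a parallelogram to the unit cube and stratifies the part of $E$ inside it. Near each stratum we decouple using just one defining function, and we measure progress by the decrease in volume. Section \ref{sec:patch} gives the decoupling near one stratum, by the iteration of Pramanik and Seeger \cite{PS}. Section \ref{sec:cover} gives the stratification, an elementary relative of the Yomdin--Gromov lemma \cite{BN}. For an earlier use of o-minimality to obtain uniform bounds in harmonic analysis, see \cite{BGZZ}.

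Section \ref{sec:definable} carries out the iteration. An $\ell^p$ decoupling need not hold for a subfamily with the cardinality of that subfamily, as the caps along a line in the hyperbolic paraboloid show. To multiply successive decouplings, we therefore need the pieces to be cut later into similar numbers of parts. We arrange this by making the later history of a piece a definable function of its position, and including that function in the stratification.

Section \ref{sec:poly} proves Theorem \ref{thm:main} and Corollary \ref{cor:smooth}, and Section \ref{sec:convex} proves Theorem \ref{thm:convex}. Repeated affine rescaling, the removal of a thin direction, and the Taylor reduction from smooth functions to polynomials are ideas we take from \cite{LY21,LY24,LY}.

\subsection{Notation}\label{sec:notation}
\begin{enumerate}
\item A \emph{parallelogram} is a set $R=\lambda_R([-1,1]^m)$, where $\lambda_R$ is an affine bijection. Its \emph{width} is its inradius, and $\mu R$ is its concentric dilate. If $T\sub R$, then $\mu T\sub\mu R$ for $\mu\ge1$.
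\item A family is \emph{boundedly overlapping} if, for each $\mu\ge 1$, $\sum_R1_{\mu R}$ is bounded independently of $\delta$. We allow repeated members. Their multiplicity is bounded, so they can be deleted at the end.
\item $N_\delta(E)$ is the closed $\delta$-neighbourhood of $E$, and $N^\phi_\delta(R)=\{(x,t):x\in R,\ |t-\phi(x)|\le\delta\}$.
\item $\ell_x(y)=\phi(x)+\nabla\phi(x)\cdot(y-x)$. A set $R$ is \emph{$(\phi,\delta)$-flat} if $|\phi(y)-\ell_x(y)|\le\delta$ for all $x,y\in R$.
\end{enumerate}
We use three elementary properties of $D=D_{p,q}$. The first follows from Fubini's and Minkowski's inequalities.
\begin{enumerate}
\item[(D1)] $D(\{\pi^{-1}S\})\le D(\{S\})$ for every surjective affine map $\pi$.
\item[(D2)] $D(\cS_1\cup\dots\cup\cS_M)\le M\max_iD(\cS_i)$. In particular, $D(\cS)\le\#\cS$.
\item[(D3)] If the members of $\cT(S)$ lie in $S$, then $D(\bigcup_{S\in\cS}\cT(S))\le D(\cS)\max_SD(\cT(S))$.
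\end{enumerate}

\section{Decoupling for patches of almost constant rank}\label{sec:patch}

\fbox{Notation} The dimensions $k,r$ and that of the domain of $\phi$ are at most $m$. The letter $C$ denotes constants depending only on $m$. We fix a small $\theta>0$ with $1/\theta$ an integer. To a scale $\rho$ we attach
\[
\kappa=\rho^\theta,\qquad L=\rho^{-\theta^2},
\]
and we write $X\preceq Y$ for $|X|\le L^CY$. We take $\theta$ so small that all these powers $L^C$ are at most $\kappa^{-1/4}$. We then take $\rho$ so small that $L$ exceeds every constant that appears.

\subsection{Setup}
Say that a symmetric $k\times k$ matrix $q$ has \emph{rank $r$ at scale $\rho$} if $r$ of its eigenvalues have modulus at least $L^{-1}$ and the others have modulus at most $\rho^4$.

\begin{lem}\label{lem:matrix}
Suppose that $\|q\|\preceq1$ and that $q$ has rank $r$ at scale $\rho$. Then the coordinates can be split as $y=(u,v)\in\R^r\times\R^{k-r}$ so that, with $B=-q_{uu}^{-1}q_{uv}$,
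\begin{equation}\label{eq:matrix}
\|q_{uu}^{-1}\|\preceq1,\qquad\|B\|\le C,\qquad\big\|q\tbinom BI\big\|\preceq\rho^4.
\end{equation}
\end{lem}
\begin{proof}
Write $q=V\Sigma V^T+q'$, where $V$ has $r$ orthonormal columns, $\|\Sigma^{-1}\|\le L$ and $\|q'\|\le\rho^4$. By the Cauchy--Binet formula, some $r$ rows of $V$ form a matrix $V_u$ with $\|V_u^{-1}\|\le C$. Let $V_v$ consist of the other rows. If $q'=0$, then $q_{uu}=V_u\Sigma V_u^T$, $B=-(V_u^T)^{-1}V_v^T$ and $q\binom BI=0$. Restoring $q'$ changes $q_{uu}^{-1}$ and $B$ by $O(L^C\rho^4)$.
\end{proof}

\begin{defn}\label{defn:patch}
A \emph{patch} at scale $\rho$ consists of a $C^3$ function $\phi$ on a convex set and a $C^2$ map $\gamma$ into that set, defined on a ball $|y-y_0|\le L\kappa$ in $\R^r\times\R^{k-r}$. We require that the derivatives of $\phi$ of orders $1,2,3$ and those of $\gamma$ of orders $1,2$ have norm at most $L$. With $q=D\gamma^TD^2\phi(\gamma)D\gamma$ and $B=-q_{uu}^{-1}q_{uv}$, we also require that on the whole ball
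\begin{equation}\label{eq:patch}
\|q_{uu}^{-1}\|\preceq1,\qquad\|B\|\le C,\qquad\big\|D^2\phi(\gamma)D\gamma\tbinom BI\big\|\preceq\rho^2 .
\end{equation}
\end{defn}

Fix a patch, and note that $\|DB\|\preceq1$. Write $y_0=(u_0,v_0)$, and for $z=(x,t)$ put
\[
\Phi(u;z)=t-\ell_{\gamma(u,v_0)}(x).
\]
This is affine in $z$. With $\gamma$ evaluated at $(u,v_0)$,
\begin{equation}\label{eq:dPhi}
\partial_u\Phi=-(\partial_u\gamma)^TD^2\phi(\gamma)(x-\gamma).
\end{equation}
Differentiating again gives
\begin{equation}\label{eq:ddPhi}
\partial_u^2\Phi=q_{uu}(y_0)+O(L^C\kappa)\qquad\text{if }|x-\gamma(y_0)|\preceq\kappa .
\end{equation}

\subsection{Covering by planks}
\begin{lem}\label{lem:leaf}
There is $C_1=C_1(m)$ with the following property. If $|y-y_0|\le\kappa$, then there is $\tilde u$ with $|\tilde u-u_0|\le C_1\kappa$ such that
\[
|\nabla\phi(\gamma(y))-\nabla\phi(\gamma(\tilde u,v_0))|\preceq\rho^2,\qquad|\Phi(\tilde u;z)|\preceq\rho^2,\qquad|\partial_u\Phi(\tilde u;z)|\preceq\rho
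\]
for all $z$ within distance $\rho^2$ of $(\gamma(y),\phi(\gamma(y)))$.
\end{lem}
\begin{proof}
Write $y=(u,v)$, $w=v_0-v$ and $x=\gamma(y)$. The vector field $(Bw,w)$ has size at most $C\kappa$ and Lipschitz constant $\preceq\kappa$. In unit time its flow takes $y$ to a point $(\tilde u,v_0)$. Along any trajectory, $\xi=\nabla\phi(\gamma)$ satisfies $|\dot\xi|\preceq\rho^2$, by \eqref{eq:patch}. This gives the first estimate. The derivative of $\ell_\gamma(x)$ along a trajectory is $\dot\xi\cdot(x-\gamma)$, which is also $\preceq\rho^2$.

For $|h|\le\rho$, flow backwards from $(\tilde u+h,v_0)$ for unit time. By Gr\"onwall's inequality we reach a point $y'$ with $|y'-y|\le2\rho$. Hence, by Taylor's theorem,
\[
\Phi(\tilde u+h;x,\phi(x))=\phi(x)-\ell_{\gamma(y')}(x)+O(L^C\rho^2)=O(L^C\rho^2).
\]
As $\|\partial_u^2\Phi\|\preceq1$, this implies $|\partial_u\Phi(\tilde u;x,\phi(x))|\preceq\rho$. Moving $z$ by $\rho^2$ changes $\Phi$ and $\partial_u\Phi$ by $O(L^C\rho^2)$.
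\end{proof}

We attach to the patch the set
\[
\cU=\{u\in\rho^{1/2}\Z^r:|u-u_0|\le2C_1\kappa\},\qquad \#\cU\sim(\kappa\rho^{-1/2})^r .
\]
It contains a lattice point nearest to $\tilde u$. When $r=0$, it is a single point.

\subsection{Decoupling into planks}
\begin{prop}\label{prop:plank}
For each $u\in\cU$, let $\Pi_u$ be a set of points $z=(x,t)$ on which
\begin{equation}\label{eq:plank}
|x-\gamma(y_0)|\preceq\kappa,\qquad|\Phi(u;z)|\preceq\rho,\qquad|\partial_u\Phi(u;z)|\preceq\rho^{1/2}.
\end{equation}
If $2\le p\le\frac{2(r+2)}r$, then $D_{p,p}(\{\Pi_u\})\le\rho^{-C\theta-r\alpha/2}$. If $q_{uu}$ is positive definite, then also $D_{p,2}(\{\Pi_u\})\le\rho^{-C\theta}$.
\end{prop}
\begin{proof}
We may assume $r\ge1$. For $0\le i\le1/\theta$, consider the dyadic cubes $J$ of side $\sim\kappa^{i/2}$ that meet $\cU$. Choose $u_J\in J\cap\cU$, and put $\Pi_J=\bigcup_{u\in J\cap\cU}\Pi_u$. There are $O(1)$ cubes at the first level, and each cube at the last level contains $O(1)$ points of $\cU$. Since $L^{1/\theta}=\rho^{-\theta}$, it suffices by (D2) and (D3) to prove that the children $J'$ of each $J$ satisfy
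\begin{equation}\label{eq:onestep}
D_{p,p}(\{\Pi_{J'}\})\preceq\kappa^{-r\alpha/2},
\end{equation}
and $D_{p,2}(\{\Pi_{J'}\})\preceq1$ in the definite case.

Let $J$ be at level $i<1/\theta$ and put $s=\kappa^i$, so that $\rho\le\kappa s$. Put $M=q_{uu}(y_0)$. The affine map
\[
z\mapsto(U,T)=(\partial_u\Phi(u_J;z),\Phi(u_J;z))
\]
is surjective, by \eqref{eq:dPhi} and the invertibility of $q_{uu}$. Let $z\in\Pi_u$ with $u\in J'$, and put $h=u-u_J=O(s^{1/2})$. Taylor's theorem, \eqref{eq:ddPhi} and \eqref{eq:plank} give
\[
|U+Mh|\preceq(\kappa s)^{1/2},\qquad|T+U\cdot h+\tfrac12h^TMh|\preceq\kappa s.
\]
Subtract $\frac12(U+Mh)^TM^{-1}(U+Mh)$ from the second expression. We obtain
\[
|T-\tfrac12U^TM^{-1}U|\preceq\kappa s,\qquad|U+M(u_{J'}-u_J)|\preceq(\kappa s)^{1/2}.
\]
Both $\|M\|$ and $\|M^{-1}\|$ are $\preceq1$. So a linear change of variables, diagonalising $M$ and rescaling parabolically by $L^Cs$, places these sets in caps as in Theorem \ref{thm:BD}, at a scale $L^C\kappa$. The centres split into $\preceq1$ separated sets. Theorem \ref{thm:BD} with $\eps=\theta$, together with (D1) and (D2), now gives \eqref{eq:onestep} and its $\ell^2$ version, because $\kappa^{-\theta}=L$.
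\end{proof}

\section{Covering a definable set by patches}\label{sec:cover}

We use the following facts from \cite[Chapters 3, 4, 6 and 7]{vdD}. First-order formulas in definable sets define definable sets. Finitely many definable sets admit a common decomposition into finitely many $C^3$ cells, for any ordering of the coordinates. A non-empty definable set $\Gamma$ satisfies $\dim(\overline\Gamma\setminus\Gamma)<\dim\Gamma$. A definable family of non-empty sets has a definable choice function.

\subsection{Scales}
For a small parameter $\sigma>0$, put $\sigma_i=\sigma^{\theta^{-3i}}$ and
\[
\eta_k=\sigma_{(k+1)(m+2)},\qquad-1\le k\le m.
\]
For $0\le k\le m$, let $\Sigma_k$ consist of the $m+1$ numbers $\sigma_i$ strictly between $\eta_k$ and $\eta_{k-1}$. For $\rho\in\Sigma_k$,
\begin{equation}\label{eq:scales}
L\ge\eta_{k-1}^{-1/\theta},\qquad L\kappa<\eta_{k-1},\qquad\eta_k\le\rho^3.
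\end{equation}
The intervals $(\rho^4,\rho^{\theta^2})$, $\rho\in\Sigma_k$, are disjoint. So for any symmetric $k\times k$ matrix $q$, one of them contains the modulus of no eigenvalue. Thus $q$ has some rank $r$ at that scale.

If $\|q\|\preceq1$, we call the first such $\rho$, the rank $r$, and the first splitting of coordinates satisfying \eqref{eq:matrix} the \emph{spectral data} of $q$. We identify a scale $\sigma_i$ with its index. The spectral data then form a semialgebraic function of $(q,\sigma)$ with finitely many values.

\subsection{The covering lemma}
\begin{lem}\label{lem:cover}
Let $1\le j\le m$, and let $\{F_t\}$ be a definable family of compact subsets of $[-1,1]^j$, where the parameter $t$ includes a small $\sigma$. For each $k\le j$ and each ordering of the coordinates, suppose that every $2$-jet of a map $\R^k\to\R^{j-k}$ is given a \emph{label} from a finite set, depending definably on the jet and on $t$.

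Then there are finitely many definable families of $C^3$ maps $g_\nu:U_\nu\to\R^{j-k_\nu}$, with $U_\nu\sub\R^{k_\nu}$ open and possibly empty, such that the following holds for every $t$. Write $k=k_\nu$ and
\[
X_\nu=\{y:\text{the open ball of radius $\eta_{k-1}$ about $y$ lies in }U_\nu\}.
\]
\begin{enumerate}
\item In a fixed ordering of the coordinates, the graph of $g_\nu$ lies in $F_t$. All its $2$-jets have the same label, which depends only on $\nu$.
\item $\|Dg_\nu\|\le C$. If $X_\nu\ne\varnothing$, the second and third partial derivatives of $g_\nu$ are bounded by $\eta_{k-1}^{-4}$.
\item For each $z\in F_t$ there are $\nu$ and $y\in X_\nu$ with $|z-(y,g_\nu(y))|\le C\eta_{k_\nu}$. If $k_\nu=j$, then $z=y$.
\end{enumerate}
\end{lem}
\begin{proof}
We construct definable subsets $Z_j=F_t,Z_{j-1},\dots,Z_{-1}=\varnothing$ of $F_t$ with $\dim Z_k\le k$. All cell decompositions are made in the total space, with $t$ listed first. Their number of cells is therefore independent of $t$. Dimensions refer to the fibres.

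Given $Z_k$, decompose it into $C^3$ cells. At each point of a $k$-dimensional cell, the tangent space is a graph of slope at most $C$ over some coordinate $k$-plane. Sort the points by the first such plane, and decompose again with the coordinates of that plane listed first. The new $k$-dimensional cells are graphs of $C^3$ maps $g$ over open sets, with $\|Dg\|\le C$.

Write $\eta=\eta_{k-1}$. Decompose the domains once more, so that on each cell the label is constant, and so is the truth value of each inequality
\begin{equation}\label{eq:derivatives}
|\partial^{a}g_i|\le\eta^{-2(|a|-1)},\qquad|a|=2,3.
\end{equation}
The resulting $k$-dimensional graphs $\Gamma_\nu$ are those of the lemma, and they satisfy (1). Let $Z_{k-1}$ consist of the rest of $Z_k$ together with the sets $\overline{\Gamma_\nu}\setminus\Gamma_\nu$.

Suppose that $U_\nu$ contains a ball of radius $\eta$. If \eqref{eq:derivatives} failed with $|a|=2$, that derivative would have constant sign on the ball. A first derivative would then vary by more than $\eta^{-1}$, which is impossible. Similarly, a failure with $|a|=3$ would make a second derivative vary by more than $\eta^{-3}$. This proves (2).

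If $y\in U_\nu\setminus X_\nu$, join $y$ to a nearest point outside $U_\nu$. The map $g_\nu$ is $C$-Lipschitz on the half-open segment, so $(y,g_\nu(y))$ is within $C\eta$ of $\overline{\Gamma_\nu}\setminus\Gamma_\nu$. Thus each point of $Z_k$ either lies over some $X_\nu$ with $k_\nu=k$, or is within $C\eta_{k-1}$ of $Z_{k-1}$. Starting from $Z_j$, we stop at some $k\ge0$ after moving at most $C(\eta_{j-1}+\dots+\eta_k)$. This proves (3).
\end{proof}

\section{Decoupling for definable sets}\label{sec:definable}

In this section we prove Theorem \ref{thm:definable}. Taking closures, we may assume that $E=E_s$ is compact. Put $\sigma=\delta^c$, where the rational number $c=c(m,\theta)$ is chosen so that $\eta_m=\delta^\theta$. We may assume that $\delta\ll_{m,\theta}1$, since otherwise we can use the cubes of width $\delta$ in a tiling that meet $E$.

\subsection{Setup}
A \emph{state of order $j$}, where $0\le j\le m$, is a parallelogram $R$ with a parametrisation $\lambda_R(x)=b+Gx$ of the following kind.
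\begin{itemize}
\item Each of the last $m-j$ columns of $G$ has length $\delta$ and is orthogonal to all the other columns.
\item If $j\ge1$, the matrix $G'$ of the first $j$ columns has least singular value $w(R)\ge\delta$.
\end{itemize}
A state has width at least $\delta$. Its \emph{height} is the non-negative number
\[
2j+\frac{\log(|\det G|/\delta^m)}{\log(1/\sigma)} .
\]

We record the history of a piece by a word $\tau$ in the letters $\mathsf e$ (end), $\mathsf f$ (freeze a direction) and $(\rho,r)$ (cut at scale $\rho$ with rank $r$). Let $e(\tau)$ count the letters $\mathsf e$ and $\mathsf f$. With products over the letters $(\rho,r)$, put
\[
N_\tau=\prod\rho^{-r/2},\qquad V_\tau=\prod\rho^{1+r/2},\qquad K_\tau=\delta^{-\theta e(\tau)}\prod\rho^{-\theta}.
\]

\fbox{Notation} Implicit constants below may depend on the family, on $\theta$ and on the integer $H$. In decoupling estimates they may also depend on $p$ and $\Lambda$. The letter $C$ still depends only on $m$.

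\begin{prop}\label{prop:induction}
For each integer $H\ge0$ there are a finite set of words and a constant $A_H$ such that the following holds. To every $s$, $\delta$ and state $R$ of order $j$ and height less than $H$, one can assign finite families $\cT_\tau(R)$ of parallelograms, indexed by these words, with the following properties.
\begin{enumerate}
\item[(a)] The set $\cW(R)=\{\tau:\cT_\tau(R)\ne\varnothing\}$ is a definable function of $(s,\delta,R)$.
\item[(b)] Together the families cover $E\cap R$, and $\sum_T1_{\mu T}\le A_H\mu^{A_H}$ for $\mu\ge1$. Each member has width at least $\delta$ and lies in $A_HR\cap N_{2m\delta}(E)$.
\item[(c)] If $T\in\cT_\tau(R)$, then $e(\tau)\le j+1$ and
\begin{gather*}
\#\cT_\tau(R)\gtrsim K_\tau^{-C}N_\tau,\qquad K_\tau^{-C}V_\tau\lesssim|T|/|R|\lesssim K_\tau^CV_\tau,\\
D_{p,p}(\{\Lambda T':T'\in\cT_\tau(R)\})\lesssim K_\tau^CN_\tau^\alpha .
\end{gather*}
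The last estimate holds for $\Lambda\ge1$ and $2\le p\le\frac{2(n+2)}n$.
\end{enumerate}
\end{prop}

The families themselves need not be chosen definably.

\begin{proof}[Proof of Theorem \ref{thm:definable} assuming Proposition \ref{prop:induction}]
The cube $[-1,1]^m$ is a state of order $m$ and height $2m+m/c$, which is independent of $\delta$. Let $\cT_\tau$ be its families. Property (b) gives (1) and (2). If $T\in\cT_\tau$, then
\[
\delta^m\lesssim|T|\lesssim\delta^{-C(m+1)\theta}\prod\rho^{1-C\theta}.
\]
For small $\theta$ this gives $\prod\rho\gtrsim\delta^{2m+2}$, and so $K_\tau\lesssim\delta^{-3(m+1)\theta}$. Now (c) gives (3), once $\theta$ is small in terms of $m$ and $\eps$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:induction}}
We induct on $H$, the case $H=0$ being vacuous. Assume the result for $H$, and let $R$ have height less than $H+1$.

We will cover $E\cap R$ by finished parallelograms and by states $R'\sub CR$ of height less than $H$, called \emph{children}. The children will satisfy $\sum1_{\mu R'}\lesssim\mu^{O(1)}$. Since a member $T$ of a family of $R'$ satisfies $\mu T\sub\mu A_HR'$, property (b) passes from the children to $R$.

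There will be $O(\delta^{-m})$ children and finished pieces. Hence the decoupling estimate in (c) is trivial for $\delta$ bounded below, and in proving it we may assume that $\delta$ is small in terms of $p$, $\Lambda$ and $A_H$.

If $j=0$, then $R$ is a cube of width $\delta$. Put $\cT_{\mathsf e}(R)=\{R\}$ if $R$ meets $E$, and leave all other families empty. For $j\ge1$ there are two cases.

\subsubsection{The case $w(R)\le\delta^{1-\theta}$}
Choose definably the principal axes $e_1,\dots,e_j$ of the image of the unit ball under $G'$, with semi-axes $a_1\ge\dots\ge a_j=w(R)$. For $|h|\le ja_j$, let $R_h$ be the state of order $j-1$ with centre $b+he_j$ and columns
\[
ja_1e_1,\ \dots,\ ja_{j-1}e_{j-1},\ \delta e_j,
\]
followed by the last $m-j$ columns of $G$. Then $R_h\sub CR$ and $\delta^\theta\le|R_h|/|R|\le C$. So the height has dropped by at least $1$.

For each value taken by $\cW(R_h)$, select a maximal $\delta$-separated set among the $h$ giving that value. The selected $R_h$ are the children. They cover $R$, there are $O(\delta^{-\theta})$ of them, and their $\mu$-dilates overlap $O(\mu)$ times. Let $\cT_{\mathsf f\tau}(R)$ be the union of their families $\cT_\tau(R_h)$.

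Then $\mathsf f\tau\in\cW(R)$ if and only if $\tau\in\cW(R_h)$ for some $|h|\le ja_j$. This gives (a). Property (c) follows from (D2), since $K_{\mathsf f\tau}=\delta^{-\theta}K_\tau$.

\subsubsection{The case $w(R)>\delta^{1-\theta}$}
For $P\sub\R^j$, write $P^R=\lambda_R(P\times[-1,1]^{m-j})$. Let $F_R\sub[-1,1]^j$ be the projection of $\lambda_R^{-1}(E\cap R)$ to the first $j$ coordinates. These sets form a definable family, and $E\cap R\sub(F_R)^R$.

\smallskip\noindent\underline{Step 1: Labels.}
Let $k<j$. Consider a $2$-jet of a map $g$ at $y\in\R^k$ which satisfies the bounds of Lemma \ref{lem:cover}(2) and has $(y,g(y))\in[-1,1]^j$. Let $\psi$ be the first component of $g$. Let $\rho$, $r$ and the splitting $y=(u,v)$ be the spectral data of $D^2\psi(y)$, and let $B(y)$ be the matrix in \eqref{eq:matrix}.

Write points of $\R^j$ as $(u',v',t,z')$, where $t$ is the coordinate corresponding to $\psi$. With $\ell_y$ the tangent function of $\psi$, let $P_y$ be the parallelogram
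\begin{equation}\label{eq:Py}
\begin{gathered}
|v'-v|_\infty\le\kappa,\qquad|u'-u-B(y)(v'-v)|_\infty\le\rho^{1/2},\\
|t-\ell_y(u',v')|\le L^2\rho,\qquad|z'|_\infty\le1.
\end{gathered}
\end{equation}
Its matrix is a bounded shear times a diagonal matrix with entries $\rho^{1/2}$, $\kappa$, $L^2\rho$ and $1$. So its least singular value is at least $\rho\ge\delta^\theta$, and $P_y^R\sub2R$ is a state of order $j$. Moreover,
\begin{equation}\label{eq:volume}
|P_y^R|/|R|=\kappa^{k-r}L^2\rho^{1+r/2}\le\sigma,
\end{equation}
so its height is less than $H$.

Label the jet by its spectral data together with the set $\cW(P_y^R)$. Give all other jets, including those with $k=j$, a dummy label. By (a) for $H$, this labelling is definable and takes finitely many values. Apply Lemma \ref{lem:cover} to $F_R$ with these labels, and ignore those $\nu$ with $X_\nu=\varnothing$.

\smallskip\noindent\underline{Step 2: Finished pieces.}
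For each $\nu$ with $k_\nu=j$, put $a=\eta_{j-1}/(2j)$ and take a maximal $a$-separated subset of $X_\nu$. The cubes $P$ of width $a$ centred at its points cover $X_\nu$ and lie in $F_R$. Let $\cT_{\mathsf e}(R)$ consist of the sets $P^R$.

These lie in $N_{2m\delta}(E)$, since the last $m-j$ columns of $G$ have length $\delta$. They have width at least $\delta$, since $a\ge\delta^\theta$. Their $\mu$-dilates overlap $O(\mu^j)$ times. There are $O(\delta^{-m\theta})$ of them, each of volume between $\delta^{m\theta}|R|$ and $|R|$. So (c) holds for $\tau=\mathsf e$.

\smallskip\noindent\underline{Step 3: Children.}
Let $k=k_\nu<j$. The label of $\nu$ consists of $\rho$, $r$, a splitting, and a set of words $\cW_\nu$. Let $Y_\nu$ be a maximal $\kappa/2$-separated subset of $X_\nu$, so that $\#Y_\nu\lesssim\kappa^{-k}$.

By \eqref{eq:matrix}, \eqref{eq:scales} and Lemma \ref{lem:cover}, each $y_0=(u_0,v_0)\in Y_\nu$ is the centre of a patch with $\phi=\psi$ and $\gamma$ the identity. The children of this patch are the states $P_{(u,v_0)}^R$, $u\in\cU$. The label is constant on $U_\nu$, so
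\begin{equation}\label{eq:uniform}
\cW(P_{(u,v_0)}^R)=\cW_\nu\qquad\text{for every }u\in\cU.
\end{equation}
Define $\cT_{(\rho,r)\tau}(R)$ to be the union of the families $\cT_\tau$ of all children whose label has the given $\rho$ and $r$.

Thus $(\rho,r)\tau\in\cW(R)$ exactly when $X_\nu\ne\varnothing$ for some $\nu$ with this $(\rho,r)$ and with $\tau\in\cW_\nu$. Also, $\mathsf e\in\cW(R)$ exactly when $X_\nu\ne\varnothing$ for some $\nu$ with $k_\nu=j$. This proves (a).

\smallskip\noindent\underline{Step 4: Covering.}
Let $z=(u',v',t,z')\in F_R$ lie in no cube from Step 2. By Lemma \ref{lem:cover}(3) and \eqref{eq:scales}, it is within $\rho^2$ of some $(y,g_\nu(y))$ with $k_\nu<j$, where $|y-y_0|\le\kappa/2$ for some $y_0\in Y_\nu$. In particular, $|v'-v_0|\le\kappa$. In this patch, \eqref{eq:dPhi} reads
\begin{equation}\label{eq:Psi}
\partial_u\Phi(u;z)=-\psi_{uu}(u,v_0)\,(u'-\Psi(u)),\qquad\Psi(u)=u+B(u,v_0)(v'-v_0).
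\end{equation}
Take $\tilde u$ from Lemma \ref{lem:leaf}. Then $|u'-\Psi(\tilde u)|\preceq\rho$. Choose $u\in\cU$ with $|u-\tilde u|_\infty\le\rho^{1/2}/2$. Since $\|D\Psi-I\|\preceq\kappa$, we have $|u'-\Psi(u)|_\infty\le\rho^{1/2}$. By Taylor's theorem and \eqref{eq:ddPhi},
\[
|\Phi(u;z)|\le L^C\rho^{3/2}+CL\rho\le L^2\rho .
\]
Hence $z\in P_{(u,v_0)}$.

\smallskip\noindent\underline{Step 5: Overlap.}
There are $O(1)$ indices $\nu$, so fix one. Suppose first that $\mu\le\kappa^{-1/2}$, and let $z=(u',v',t,z')\in\mu P_{(u,v_0)}$. Then $(u',v')$ is within $C\mu\kappa$ of $y_0$, which leaves $O(\mu^k)$ choices of $y_0$. For each of them, the map $\Psi$ in \eqref{eq:Psi} satisfies $\|D\Psi-I\|\le1/2$, and $|u'-\Psi(u)|_\infty\le\mu\rho^{1/2}$. This leaves $O(\mu^r)$ choices of $u$.

If $\mu>\kappa^{-1/2}$, we use the total number of children of $\nu$, which is $O(\rho^{-k})=O(\mu^{2k/\theta})$. This completes the proof of (b).

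\smallskip\noindent\underline{Step 6: Cardinality and decoupling.}
Let $(\rho,r)\tau\in\cW(R)$. By \eqref{eq:uniform}, there is a patch all of whose children have non-empty $\cT_\tau$. Therefore
\[
\#\cT_{(\rho,r)\tau}(R)\gtrsim(\kappa\rho^{-1/2})^rK_\tau^{-C}N_\tau\ge K_{(\rho,r)\tau}^{-C}N_{(\rho,r)\tau}.
\]
The volume bounds follow from \eqref{eq:volume}.

The $\Lambda$-dilates of the members of $\cT_\tau(P_y^R)$ lie in $\Lambda A_HP_y^R$, and we may assume that $\Lambda A_H\le L$. By \eqref{eq:Py} and \eqref{eq:Psi}, the projections of the sets $LP_{(u,v_0)}$ to the coordinates $(u',v',t)$ satisfy \eqref{eq:plank}. Also,
\begin{equation}\label{eq:rank}
r\le k\le\min(j-1,\dim E)\le n,
\end{equation}
so Proposition \ref{prop:plank} applies for our range of $p$. There are $O(\rho^{-m\theta})$ patches at scale $\rho$. By (D1)--(D3) and the induction hypothesis, the required decoupling constant is
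\[
\lesssim\rho^{-m\theta}\cdot\rho^{-C'\theta-r\alpha/2}\cdot K_\tau^CN_\tau^\alpha,
\]
where $C'$ is the constant of Proposition \ref{prop:plank}. This is at most $K_{(\rho,r)\tau}^CN_{(\rho,r)\tau}^\alpha$ if $C\ge m+C'$. In particular, $C$ does not grow with $H$. This proves (c) and closes the induction. \qed

\section{Decoupling for polynomials and smooth functions}\label{sec:poly}

\fbox{Notation} Implicit constants in the geometric estimates of Sections \ref{sec:S} and \ref{sec:U} depend only on $n,d$.

\subsection{Sublevel sets}\label{sec:S}
The sets $E=\{x\in[-1,1]^n:|\phi(x)|\le\delta\}$, with $\phi\in\mathcal P_{n,d}$, form a semialgebraic family. On $N_{2n\delta}(E)\sub[-2,2]^n$ we have $|\phi|\lesssim\delta$. So for $n\ge2$, Theorem \ref{thm:definable} in $\R^n$ gives $S(n)$. For $n=1$, the set $E$ is a union of $O(1)$ intervals, which we thicken by $\delta$.

\subsection{Graphs}\label{sec:U}
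Apply Theorem \ref{thm:definable}, with $m=n+1$, to the graphs of the polynomials $\phi\in\mathcal P_{n,d}$ over $[-1,1]^n$. Let $T\in\cT$, and let $T^\flat$ be its projection to $\R^n$.

We have $|t-\phi(x)|\lesssim\delta$ on $T$, so the vertical chord through the centre of $T$ has length $O(\delta)$. Take a supporting hyperplane at an end of this chord. By central symmetry, $T$ lies in a slab $|t-\ell(x)|\lesssim\delta$, where $\ell$ is affine and its graph passes through the centre of $T$. Hence $|\phi-\ell|\lesssim\delta$ on $T^\flat$. Since $\phi-\ell$ is a polynomial of degree at most $d$, it is $O(\mu^d\delta)$ on $\mu T^\flat$. As $T$ has width at least $\delta$, it follows that
\begin{equation}\label{eq:lift}
N_{\mu\delta}^\phi(\mu T^\flat)\sub O(\mu^d)\,T,\qquad\mu\ge1 .
\end{equation}

By John's theorem there is a rectangle $T'$ with $T^\flat\sub T'\sub nT^\flat$. Let $a_i\ge\delta$ be its half-sides. In the directions of its edges, Markov's inequality gives
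\[
|\partial_i\partial_l\phi|\lesssim\min\big(1,\delta/(a_ia_l)\big)\quad\text{on }T'.
\]
For a large integer $M=M(n,d)$, cut the $i$-th side of $T'$ into $\min(M,\lfloor a_i/\delta\rfloor)$ equal parts. Each new half-side $a_i'$ is at least $\delta$, and either $a_i'=a_i/M$ or $a_i'<2\delta$. Therefore
\[
a_i'a_l'|\partial_i\partial_l\phi|\lesssim\delta/M+\delta^2,
\]
and the small rectangles are $(\phi,\delta)$-flat when $\delta\ll_{n,d}1$.

Let $\mathcal R$ consist of the small rectangles that meet $T^\flat$, for all $T\in\cT$. They cover $[-1,1]^n$. They have diameter $O(1/M+\delta)$, so they lie in $[-2,2]^n$. Also, $\#\mathcal R\sim\#\cT$.

If $R$ comes from $T$, then \eqref{eq:lift} gives $N_{\mu\delta}^\phi(\mu R)\sub O(\mu^d)T$. So $\mathcal R$ inherits bounded overlap from $\cT$. By (D2) and (D3), for each fixed $\Lambda\ge1$ the sets $N_{\Lambda\delta}^\phi(\Lambda R)$ are $\ell^p(L^p)$ decoupled at cost $O(\delta^{-\eps})$. This proves $U(n)$, and hence $Z(n)$.

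Finally, the range of $p$ entered Section \ref{sec:definable} only through \eqref{eq:rank}. For a graph in $\R^{n+1}$, the value $r=n$ forces $k=n$ and $j=m$. The graph of $g_\nu$ is then an open piece of an affine image of $E$, and it has non-zero Gaussian curvature. This is impossible if $\det D^2\phi\equiv0$. In that case $r\le n-1$, which gives the range $2\le p\le\frac{2(n+1)}{n-1}$. The proof of Theorem \ref{thm:main} is complete. \qed

\subsection{Proof of Corollary \ref{cor:smooth}}
We follow \cite[Section 2]{LY21}. Let $\eps<1/4$ and $d\ge2/\eps$. Tile $[-1,1]^n$ by cubes $Q$ of width $h\sim\delta^\eps$. By Taylor's theorem, on $[-2,2]^n$ we have
\[
\phi\circ\lambda_Q=\text{affine function}+Ah^2\psi_Q+e_Q,
\]
where $A=A(\phi,d)$, $\psi_Q\in\mathcal P_{n,d}$ and $\|e_Q\|_{C^2}\lesssim\delta^2$.

Apply Section \ref{sec:U} to $\psi_Q$ at scale $\delta/(2Ah^2)$, with $\Lambda=3$, and rescale back. The resulting parallelograms lie in $2Q$, are $(\phi,\delta)$-flat, and have width at least $\delta/(2Ah)\ge\delta$. Their union over $Q$ is boundedly overlapping. Summing over $Q$ costs $O(\delta^{-n\eps})$ by (D2), and $\eps$ is arbitrary. \qed

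\section{Decoupling for convex functions}\label{sec:convex}

In this section we prove Theorem \ref{thm:convex}. We use Sections \ref{sec:patch} and \ref{sec:cover} with $m=n$. Convexity lets us decouple near every stratum using $\phi$ itself, so only definite forms occur.

\subsection{Geometry of caps}
\begin{lem}\label{lem:caps}
In case (i), with constants depending only on $n,d$,
\begin{equation}\label{eq:triangle}
\beta(x,z)\lesssim\beta(y,x)+\beta(y,z)\qquad(x,y,z\in\Omega).
\end{equation}
Moreover, for $\mu\ge1$ a cap $S(y,\mu\delta)$ contains $O(\mu^n)$ points of $X$.
\end{lem}
\begin{proof}
On $[0,1]$, the convex polynomial $h(t)=\beta(y,x+t(z-x))$ lies between $0$ and $\beta(y,x)+\beta(y,z)$. Since $\beta(x,z)\le\sup h''$, Markov's inequality gives \eqref{eq:triangle}. Taking $z=y$ shows that $\beta(x,y)\sim\beta(y,x)$.

For a small constant $c$, the caps $S(x,c\delta)$, $x\in X$, are therefore disjoint. If $x\in S(y,\mu\delta)$, then
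\[
S(x,c\delta)\sub S(y,O(\mu\delta))\sub S(x,O(\mu\delta)).
\]
By convexity, $|S(x,\lambda s)|\le\lambda^n|S(x,s)|$ for $\lambda\ge1$. Comparing volumes gives the second claim.
\end{proof}

\subsection{The polynomial case}
We take $\sigma$ to be a small constant, independent of $\delta$, and put $\eta=\eta_n$. Let $\mathfrak D(\delta)$ be the supremum of $D_{p,2}(\{N_\delta^\phi(\omega_x):x\in X\})$ over all $\Omega,\phi,X$ as in case (i) and all sets $\omega_x$ with
\begin{equation}\label{eq:small}
\omega_x\sub S(x,\delta),\qquad\omega_x-\omega_x\sub\eta\,(S(x,\delta)-S(x,\delta)).
\end{equation}

It suffices to bound $\mathfrak D(\delta)$. Indeed, normalise each cap by John's theorem and pull back a fixed smooth partition of unity at scale $\sim\eta$. This splits each $f_x$ into $O_\eta(1)$ pieces, of $L^p$ norm $O_\eta(\|f_x\|_p)$, whose Fourier supports lie over sets satisfying \eqref{eq:small}.

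We claim that for $\delta\le\eta$,
\begin{equation}\label{eq:recursion}
\mathfrak D(\delta)\le A\sum_{\rho\in\Sigma_0\cup\dots\cup\Sigma_n}\rho^{-C\theta}\,\mathfrak D(\delta\rho^{-1/4}),
\end{equation}
where $A$ is independent of $\sigma$ and $\delta$.

\smallskip\noindent\underline{Step 1: Patches.}
By affine invariance, we may assume that $c[-1,1]^n\sub\Omega\sub[-1,1]^n$ with $c=c(n)$, and that $\ell_0=0$. Then $\phi$ has coefficients $O_{n,d}(1)$, and $\omega_x$ has diameter $O(\eta)$.

Apply Lemma \ref{lem:cover} to the semialgebraic family of sets
\[
F=\{x\in[-1,1]^n:D^2\phi(x)\ge0\}\supseteq\Omega.
\]
For $0\le k\le n$, put $\gamma(y)=(y,g(y))$, and label a jet satisfying the bounds of that lemma by the spectral data of $q=D\gamma^TD^2\phi(\gamma)D\gamma$. The number of indices $\nu$ is independent of $\sigma$.

On $F$ we have $|D^2\phi\,w|^2\le\|D^2\phi\|\,w^TD^2\phi\,w$ for all $w\in\R^n$. So \eqref{eq:matrix} implies \eqref{eq:patch}. Hence each $y_0\in X_\nu$ is the centre of a patch, and $q_{uu}$ is positive definite. Choose a maximal $\kappa$-separated set $Y_\nu\sub X_\nu$.

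\smallskip\noindent\underline{Step 2: Grouping.}
For each non-empty $\omega_x$, choose $x^*\in\omega_x$. By Lemma \ref{lem:cover}(3) and \eqref{eq:scales}, the whole of $N_\delta^\phi(\omega_x)$ is within $\rho^2$ of a point $(\gamma(y),\phi(\gamma(y)))$, where $|y-y_0|\le\kappa$ for some $\nu$ and $y_0\in Y_\nu$.

Take $\tilde u$ from Lemma \ref{lem:leaf}, let $u\in\cU$ be nearest to it, and assign $x$ to the group $(\nu,y_0,u)$. By Taylor's theorem, $N_\delta^\phi(\omega_x)$ satisfies \eqref{eq:plank}, and
\begin{equation}\label{eq:gradient}
|\nabla\phi(x^*)-\nabla\phi(\gamma(u,v_0))|\preceq\rho^{1/2}.
\end{equation}
By Proposition \ref{prop:plank} and (D2), the groups belonging to one $\nu$ have $\ell^2$ decoupling constant $O(\rho^{-C\theta})$.

\smallskip\noindent\underline{Step 3: Rescaling.}
If $x_1,x_2$ lie in the same group, then by \eqref{eq:gradient}
\[
\beta(x_1^*,x_2^*)\le(\nabla\phi(x_1^*)-\nabla\phi(x_2^*))\cdot(x_1^*-x_2^*)\preceq\rho^{1/2}.
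\]
By \eqref{eq:triangle}, all the caps $S(x,\delta)$ of the group lie in the convex body $\Omega'=S(x_1^*,\rho^{1/3})$, and $\beta\le\rho^{1/4}$ on $\Omega'\times\Omega'$. Replacing $\Omega$ by $\Omega'$ leaves these caps unchanged, and so preserves \eqref{eq:small}. Dividing $\phi$ by $\rho^{1/4}$, we see that the decoupling constant within the group is at most $\mathfrak D(\delta\rho^{-1/4})$. With (D2) and (D3), this proves \eqref{eq:recursion}.

\smallskip\noindent\underline{Step 4: Iteration.}
Put $a=4(C+1)\theta$, and fix $\sigma$ so small that $A\sum_\rho\rho^\theta\le1$. Then \eqref{eq:recursion} gives
\[
\delta^a\mathfrak D(\delta)\le\max_\rho\,(\delta\rho^{-1/4})^a\,\mathfrak D(\delta\rho^{-1/4}),\qquad\delta\le\eta.
\]
For $\eta\le\delta\le1$, Lemma \ref{lem:caps} gives $\mathfrak D(\delta)\lesssim\eta^{-n}$. Iterating, $\mathfrak D(\delta)\lesssim\delta^{-a}$ for all $\delta\le1$. Since $\theta$ is arbitrarily small, case (i) follows.

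\subsection{The smooth case}
Fix a small $\eps$. In the proof of Lemma \ref{lem:caps}, replace Markov's inequality by the interpolation inequality $\|h''\|_\infty\lesssim_N\|h\|_\infty^{1-2/N}\|h\|_{C^N}^{2/N}$. This gives
\begin{equation}\label{eq:triangle2}
\beta(x,z)\lesssim_{\phi,\eps}(\beta(y,x)+\beta(y,z))^{1-\eps}.
\end{equation}
Thus $\#X$ is bounded in terms of $\delta$, and we may assume that $\delta$ is small. The caps $S(x,\delta^{1+3\eps})$, $x\in X$, are then disjoint. The same comparison of volumes shows that a cap $S(y,\delta^{1-O(\eps)})$ contains at most $\delta^{-O(\eps)}$ points of $X$. Here the constants in the exponents depend only on $n$.

Tile $\Omega$ by cubes $Q$ of side $\sim\delta^\eps$, and put $Q^*=2Q\cap\Omega$. By a smooth partition of unity, at a cost of $O(\delta^{-n\eps})$, it suffices to treat the sets $S(x,\delta)\cap Q^*$ for a single $Q$.

Let $\phi_Q$ be the sum of $\delta^{3/2}|x|^2$ and the Taylor polynomial of $\phi$ of degree $\lceil2/\eps\rceil+2$ at the centre of $Q$. Then $\phi_Q$ is convex on $Q^*$. Its function $\beta_Q$ satisfies $\beta_Q\le1$ and $|\beta_Q-\beta|\le\delta$ there, and $|\phi_Q-\phi|\le\delta$.

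Put $\delta'=\delta^{1-2\eps}$, and choose a point $x^*$ in each non-empty set $S(x,\delta)\cap Q^*$. By \eqref{eq:triangle2}, that set lies in the $\delta'$-cap of $\phi_Q$ at $x^*$. If $x_1^*$ and $x_2^*$ are not $(\phi_Q,\delta')$-separated, then $x_2\in S(x_1^*,\delta^{1-O(\eps)})$. For a given $x_1$, this allows at most $\delta^{-O(\eps)}$ points $x_2$. A greedy colouring therefore splits the points $x^*$ into $\delta^{-O(\eps)}$ sets, each $(\phi_Q,\delta')$-separated. Case (i), applied to $\phi_Q$ on $Q^*$ at scale $\delta'$, and (D2) give a total cost of $\delta^{-O(\eps)}$. This proves case (ii). \qed

\end{document}
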